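\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\mathfrak p}
\newcommand{\Hi}{\mathcal H}
\newcommand{\delb}{\bar\partial}
\newcommand{\sms}{\mathrm{ss}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Limiting configurations for arbitrary Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(E,\Phi)$ be a polystable Higgs bundle of any rank on a compact Riemann surface. We prove that the solutions of Hitchin's equations attached to $(E,t\Phi)$ converge modulo gauge as $t\to\infty$, away from finitely many points, with no assumption on the spectral curve. The limit is determined by a piecewise quadratic minimization problem. When the spectral curve is reduced, the rate of convergence is $O(\log\log t/\log t)$, and an example shows that this is optimal.
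\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact Riemann surface of genus at least $2$, and let $(E,\Phi)$ be a polystable Higgs bundle of rank $r$ on $X$. Fix a metric on $\det E$. By the theorem of Hitchin \cite{Hi} and Simpson \cite{Si88}, for each $t>0$ there is a Hermitian metric $h_t$ on $E$ with this determinant whose Chern connection $A_t$ satisfies
\begin{equation}\label{hitchin}
F_{A_t}^\perp+t^2[\Phi\wedge\Phi^*]=0 .
\end{equation}
Here $F^\perp$ denotes the trace-free part of the curvature. The metric is unique up to automorphisms of $(E,\Phi)$. Unless $\Phi$ is nilpotent, these solutions trace out a ray which leaves every compact subset of the moduli space. We ask whether every such ray has an endpoint.

Mazzeo, Swoboda, Weiss and Witt \cite{MSWW} treated trace-free Higgs fields of rank $2$ whose determinant has simple zeroes. They showed that, away from the zeroes, the solutions converge at an exponential rate to a singular solution of a decoupled system, which they called a limiting configuration. Mochizuki \cite{Mo16} proved convergence in rank $2$ for zeroes of any order, without a rate, and found a piecewise linear rule for the parabolic weights of the limit.

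In higher rank, Collier and Li \cite{CL} treated cyclic Higgs bundles, Fredrickson \cite{Fr} smooth spectral curves under a condition on the ramification, and Na \cite{Na} a class of $\mathrm{SU}(1,2)$-Higgs bundles. The most general convergence theorems we know are those of Mochizuki and Szab\'o \cite{MS}, where the spectral curve is reduced. They prove convergence if it is locally irreducible. They prove exponential convergence if $E$ comes from a line bundle on its normalization, or carries a compatible nondegenerate symmetric pairing. Their paper is organized around two questions: whether the limit is independent of the choice of a subsequence (Q1), and whether the convergence is exponential (Q2). For general Higgs fields, the local estimates of Mochizuki \cite{Mo16} and of Sagman and Smillie \cite{SS} give limits along subsequences.

We show that Q1 always has a positive answer. Let $\p\subset X$ be the finite set where the number of distinct eigenvalues of $\Phi$ is not maximal. On $X^\times=X\setminus\p$ we have the Jordan decomposition $\Phi=\Phi^\sms+\Phi^\nil$. Identifying each $(E,h_t)$ isometrically with a fixed Hermitian bundle, we obtain a family of triples
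\[
\mathbf c_t=(A_t,\Phi^\sms,t\Phi^\nil).
\]

\begin{theorem}[Convergence theorem]\label{thm1}
For every polystable Higgs bundle $(E,\Phi)$ there are unitary gauge transformations $g_t$ over $X^\times$ such that $g_t^*\mathbf c_t$ converges in $\mathcal C^\infty_{\mathrm{loc}}(X^\times)$ as $t\to\infty$. In the limit $(A_\infty,\Phi_\infty,\Psi_\infty)$ both Higgs fields are holomorphic, and
\begin{equation}\label{decoupled}
F^\perp_{A_\infty}+[\Psi_\infty\wedge\Psi_\infty^*]=0,\qquad
[\Phi_\infty\wedge\Phi_\infty^*]=[\Phi_\infty\wedge\Psi_\infty^*]=0 .
\end{equation}
\end{theorem}

We also identify the limit. After passing to a finite cover of $X$, it is obtained from any minimizer of an explicit functional $J$, defined in terms of filtrations of $E$ and chains of lattices at the points of $\p$; see Definition~\ref{deflim}.

If the spectral curve is reduced, that is, if $\Phi$ has $r$ distinct eigenvalues at some point, then $\Psi_\infty=0$ and \eqref{decoupled} is the system of \cite{MSWW}. In this case we determine the best possible general rate. In particular, without further hypotheses the answer to Q2 is negative.

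\begin{theorem}[Rate of convergence]\label{thm2}
Suppose that the spectral curve is reduced. Then there are a metric $h_\infty$ on $E|_{X^\times}$, with rational parabolic weights, and automorphisms $a_t$ of $(E,\Phi)|_{X^\times}$, given by a positive constant on each irreducible component of the spectral curve, such that
\[
\|a_t^*h_t-h_\infty\|_{\mathcal C^s(K)}\le C_{K,s}\,\frac{\log\log t}{\log t}
\]
for every compact $K\subset X^\times$, every $s\ge0$ and all large $t$.
\end{theorem}

\begin{theorem}[Optimality of the rate]\label{thm3}
There are a stable $\mathrm{SL}(2,\C)$-Higgs bundle with reduced spectral curve on a surface of genus $4$, a circle $K\subset X^\times$ and $c>0$ such that
\[
\|g^*A_t-A_\infty\|_{\mathcal C^0(K)}\ge c\,\frac{\log\log t}{\log t}
\]
for all large $t$ and all unitary gauge transformations $g$.
\end{theorem}

For nonreduced spectral curves we do not determine the optimal rate.

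As in \cite{MSWW}, we compare the exact solution with an approximate one. The difficulty is that near a point of $\p$ different groups of eigenvalues separate at different radii $t^{-1/j}$, and each radius needs its own model solution. Minimizing $J$ makes all these models, and the model on $X^\times$, semistable at the same time. Neighbouring models then agree up to a power of $\log t$ on annuli of conformal length comparable to $\log t$. A comparison estimate based on subharmonic functions shows that this rough agreement is enough, and no linearized operator has to be inverted.

Several of the ideas have earlier sources. Wild harmonic bundles on $\PP^1$ were used as local models, with weights fixed by a matching condition, in the rank $2$ argument of \cite{Mo16}. The passage from an optimal filtration to a semistable graded object is in the spirit of Kempf \cite{Ke} and Simpson \cite{Si10}. The comparison estimate starts from Simpson's inequality \cite[Lemma 3.1]{Si88}, and patches functions by taking maxima as in Richberg \cite{Ri}.

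\section{Preliminaries on Higgs bundles and weights}

\subsection{Hitchin's equations}
For a metric $k$ on a Higgs bundle $(E,\theta)$ put $\Hi(k)=F_k+[\theta\wedge\theta^*]$. The metric is \emph{harmonic} if $\Hi(k)=0$. The integral $\int|\Hi(k)|$, with norm taken with respect to $k$, is conformally invariant. We use Hilbert--Schmidt norms for linear maps, and the sign of $\Delta$ is that of $\partial_z\partial_{\bar z}$. Constants in estimates are independent of $t$.

Write $\theta=\varphi\,dz$ and $\Hi(k)=H\,dz\wedge d\bar z$. If $\gamma$ is a holomorphic section, then
\begin{equation}\label{bochner0}
\partial_z\partial_{\bar z}|\gamma|^2=|\nabla_z\gamma|^2+|\varphi^*\gamma|^2-|\varphi\gamma|^2-\langle H\gamma,\gamma\rangle .
\end{equation}
If moreover $\gamma$ is a nowhere vanishing eigenvector of $\varphi$, this gives
\begin{equation}\label{bochner}
\partial_z\partial_{\bar z}\log|\gamma|^2=
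\frac{|(\nabla_z\gamma)^\perp|^2+|(\varphi^*\gamma)^\perp|^2-\langle H\gamma,\gamma\rangle}{|\gamma|^2},
\end{equation}
where $\perp$ denotes the component orthogonal to $\gamma$. Both formulas apply to the Higgs bundles obtained by tensor operations.

Suppose that $k$ is harmonic on $\{|z|<2\rho\}$ and that the eigenvalues of $\varphi$ are bounded by $M$. Applying \eqref{bochner0} to the section $\varphi$ of $\operatorname{End}E$ gives $\partial_z\partial_{\bar z}|\varphi|^2\ge|[\varphi^*,\varphi]|^2\ge c|\varphi|^4-CM^4$. Ahlfors' lemma then yields Simpson's estimate (see \cite[\S2]{Si90}, \cite[\S2]{Mo16})
\begin{equation}\label{simpson}
|\varphi|\le C(M+\rho^{-1})\quad\text{on }\{|z|\le\rho\}.
\end{equation}
This uses only the induced metric on $\operatorname{End}E$, so it also holds for solutions of \eqref{hitchin}, with $\theta=t\Phi$.

Locally on $X^\times$, let $\pi_i$ be the projections onto the generalized eigenspaces of $\Phi$. The next result is due to \cite{Mo16,SS}. We recall the argument.

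\begin{proposition}\label{compact}
On compact subsets of $X^\times$, and with respect to $h_t$, the field $t\Phi^\nil$ is bounded and $\pi_i-\pi_i^*$ is exponentially small in $t$. The same holds for all their covariant derivatives. Every sequence $t_\nu\to\infty$ has a subsequence along which $\mathbf c_t$ converges in $\mathcal C^\infty_{\mathrm{loc}}$, modulo gauge, to a solution of \eqref{decoupled}.
\end{proposition}

\begin{proof}
Write $\Phi=\varphi\,dz$ and $t\Phi^\nil=\psi\,dz$ on a disc, which we shrink as needed. By \eqref{simpson}, $\varphi$ is bounded. Each $\pi=\pi_i$ is a polynomial in $\varphi$ with bounded coefficients. Hence $\pi$ is bounded and $|[\pi^*,\pi]|\le C|[\varphi^*,\pi]|$. The function $y=|\pi-\pi^*|^2=2(|\pi|^2-\rk\pi)$ is at most $|[\pi^*,\pi]|^2$. So \eqref{bochner0} gives $\Delta y\ge ct^2y$, and $y$ is exponentially small by the maximum principle.

It follows that $[t\varphi^*,\psi]$ and $t^2[\varphi^*,\varphi]$ both equal $[\psi^*,\psi]$ up to exponentially small terms, each of which contains a factor $\pi_i-\pi_i^*$. As $\psi$ is nilpotent, \eqref{bochner0} gives $\Delta|\psi|^2\ge c|\psi|^4-C$. Thus $\psi$, and with it the curvature, is bounded.

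In Uhlenbeck's Coulomb gauge \cite{Uh}, $A_t$ is bounded in $W^{1,4}$. If it is bounded in $W^{s,4}$, then the holomorphic sections $\pi_i$ and $\psi$ are bounded in $W^{s+1,4}$. By interpolation $\pi_i-\pi_i^*$ is exponentially small in $W^{s,4}$. So the curvature is bounded in $W^{s,4}$, and $A_t$ in $W^{s+1,4}$. The result follows by induction and the usual patching of gauges.
\end{proof}

\subsection{Weights}
Let $\K$ be the field of meromorphic germs at $z=0$ and let $V$ be a finite-dimensional $\K$-vector space. A \emph{weight} on $V$ is a function of the form
\[
x\Big(\sum f_ae_a\Big)=\min_a(\ord f_a+x_a),\qquad x_a\in\R,
\]
for some basis $(e_a)$, which is then called \emph{adapted}. A basis is adapted exactly when every lattice $\{x\ge c\}$ is generated by multiples of its elements. It is \emph{normalized} if all $x_a\in[0,1)$, which can be arranged by multiplying the $e_a$ by powers of $z$. We say that $x$ \emph{splits} along a decomposition of $V$ if it has an adapted basis compatible with that decomposition.

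Weights are the points of the Bruhat--Tits building of $\mathrm{GL}(V)$. We use the standard facts that any two weights have a common adapted basis, and that any weight has an adapted basis compatible with a given flag; see \cite{GI} and \cite[Chapters 16--19]{Ga}. A weight induces weights on subspaces, quotients and exterior powers.

For an endomorphism $P$ we write $x(P)\ge c$ if $x(Pv)\ge x(v)+c$ for all $v$. If $Pe_b=\sum_aP_{ab}e_a$ in an adapted basis, this means that
\begin{equation}\label{entries}
\ord P_{ab}+x_a-x_b\ge c\quad\text{for all }a,b.
\end{equation}
Put $W_c(x)=\{x\ge c\}/\{x>c\}$ and $W(x)=\bigoplus_{0\le c<1}W_c(x)$. The classes $\bar e_a$ of a normalized adapted basis form a basis of this complex vector space. If $x(P)\ge0$, then $P$ acts on each $W_c(x)$, and all these actions vanish exactly when $x(P)>0$.

A second weight $y$ defines a filtration $\xi_{xy}$ of $W_c(x)$, where $\xi_{xy}(\bar v)$ is the maximum of $y(v)-c$ over the lifts $v$ of $\bar v$. In a common adapted basis normalized for $x$, this filtration is split by the $\bar e_a$, with jumps $y_a-x_a$. In particular
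\[
d(x,y)^2=\sum_a(y_a-x_a)^2
\]
does not depend on the basis. For a subspace $U$ of a vector space with filtration $\xi$, let $\deg_\xi U$ be the sum, with multiplicities, of the jumps of the induced filtration of $U$.

\subsection{Filtered Higgs bundles}
Let $S$ be a compact Riemann surface and $Z\subset S$ a finite set. A \emph{filtered bundle} is a locally free $\mathcal O_S(*Z)$-module $G$ with a weight $x_p$ on the stalk at each $p\in Z$. Its degree is
\[
\deg G=\sum_{q\notin Z}\ord_q\gamma+\sum_{p\in Z}x_p(\gamma),
\]
where $\gamma\neq0$ is a meromorphic section of $\det G$. The degree is additive for the induced weights on subbundles and quotients. Near $p\in Z$, an adapted basis defines a \emph{reference metric} $k_{\mathrm{ref}}$, in which the $e_a$ are orthogonal and $|e_a|=|z|^{x_a}$. Different adapted bases give mutually bounded metrics.

We call a meromorphic Higgs field $\psi$ on $G$ \emph{good} if at each $p\in Z$ the weight splits along a $\psi$-invariant decomposition of the stalk, with projections $\pi_{\mathfrak a}$ indexed by distinct $\mathfrak a\in z^{-1}\C[z^{-1}]$, such that
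\begin{equation}\label{good}
\psi=\sum d\mathfrak a\,\pi_{\mathfrak a}+P\,\frac{dz}{z},\qquad x_p(P)\ge0 .
\end{equation}
The summands have disjoint spectra, so each $\pi_{\mathfrak a}$ is a polynomial in $\psi/dz$ over $\K$. Hence invariant subbundles and quotients of good filtered Higgs bundles are good. Stability and semistability refer to $\psi$-invariant subbundles. Harder--Narasimhan and Jordan--H\"older filtrations exist as usual.

\begin{theoremA}[Simpson, Biquard--Boalch, Mochizuki]
A stable good filtered Higgs bundle of degree $0$ has a harmonic metric $k$ on $S\setminus Z$ such that, near each point of $Z$,
\[
\big|\log|z|\big|^{-C}k_{\mathrm{ref}}\le k\le\big|\log|z|\big|^{C}k_{\mathrm{ref}}
\]
for some $C$, and $|\pi_{\mathfrak a}-\pi_{\mathfrak a}^*|_k=O(|z|^M)$ for every $M$.
\end{theoremA}

For existence see \cite{Si90,BB} and, in this generality, \cite[Theorem 1.1]{Mo21}. The two bounds are weak forms of the norm estimate and of asymptotic orthogonality; see \cite[Chapters 7 and 8]{Mo11}.

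\bigskip
\noindent\textbf{Conventions:}
Until Section~\ref{general} we work in the \emph{split case}. This means that $(E,\Phi)$ is stable of degree $0$, that $h_t$ is harmonic for $t\Phi$, and that the distinct eigenvalues $\lambda_i$ of $\Phi$ are single-valued holomorphic $1$-forms on $X$. Here $\p$ may be any finite set containing the zeroes of the differences $\lambda_i-\lambda_{i'}$. We write $E(*\p)=\bigoplus E_i$ for the decomposition into generalized eigenbundles. Throughout,
\[
T=\log t,\qquad \eps_t=T^{-1}\log T .
\]

\section{The model solutions}

Our models are only semistable, so they need not carry harmonic metrics with the prescribed growth. We use the familiar device of scaling down the extensions in a Jordan--H\"older filtration, and record its cost. Let $S_L$ be the complement in $S$ of the discs $\{|z|<e^{-L}\}$ around the points of $Z$.

\begin{lemma}\label{model}
Let $(G,\psi)$ be a semistable good filtered Higgs bundle of degree $0$. On the underlying smooth bundle over $S\setminus Z$ there are a harmonic bundle $(\delb_0,\psi_0,k_\infty)$, isomorphic to the sum of those attached by Theorem A to the Jordan--H\"older factors, and automorphisms $g_L$ such that the following hold for large $L$, with $k_L=g_L^*k_\infty$.
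\begin{enumerate}
\item[a)] On compact sets, $g_L^{\pm1}$ and their derivatives are $O(L^C)$, and $g_L(\delb,\psi)g_L^{-1}$ converges to $(\delb_0,\psi_0)$ with all derivatives.
\item[b)] $L^{-C}k_{\mathrm{ref}}\le k_L\le L^Ck_{\mathrm{ref}}$ on the part of $S_L$ in a fixed neighbourhood of $Z$.
\item[c)] $\int_{S_L}|\Hi(k_L)|\le C/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a Jordan--H\"older filtration. At each point of $Z$ choose an adapted basis compatible with it and with the $\pi_{\mathfrak a}$. This splits the filtration holomorphically near $Z$, and we extend the splitting smoothly to $S\setminus Z$. Then
\[
\delb=\delb_0+\beta,\qquad\psi=\psi_0+\nu,
\]
where $(\delb_0,\psi_0)$ is the direct sum of the factors, and $\beta,\nu$ map each summand into the preceding ones. The form $\beta$ has compact support. Near $Z$, $\nu$ commutes with the $\pi_{\mathfrak a}$ and is $O(|dz/z|)$ with respect to $k_{\mathrm{ref}}$.

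Let $k_\infty$ be the sum of the metrics of Theorem A, and let $g_L$ act by $\delta^{-i}$ on the $i$-th summand, where $\delta<1$. Conjugation by $g_L$ replaces $\beta,\nu$ by $\beta_\delta,\nu_\delta$, multiplying each block by a positive power of $\delta$. Thus $|\Hi(k_L)|=O(\delta)$ on compact sets. Near $Z$, $\Hi(k_L)$ is conjugate under $g_L$ to
\[
[\nu_\delta\wedge\psi_0^*]+[\psi_0\wedge\nu_\delta^*]+[\nu_\delta\wedge\nu_\delta^*],
\]
with adjoints taken for $k_\infty$. Insert \eqref{good} for $\psi_0$, and use $[\nu_\delta,\pi_{\mathfrak a}^*]=[\nu_\delta,\pi_{\mathfrak a}^*-\pi_{\mathfrak a}]$. By Theorem A this expression is $O(\delta|\log|z||^{C_0}|dz/z|^2)$ for some $C_0$. All three assertions follow on taking $\delta=L^{-C_0-2}$.
\end{proof}

\section{Limiting configurations}

\subsection{A variational problem}
Fix a coordinate $z$ at each $p\in\p$, and let $V$ be the stalk of $E(*\p)$ at $p$. We usually omit $p$ from the notation. Write
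\[
\Phi=f\,\frac{dz}{z},\qquad\lambda_i=l_i\,\frac{dz}{z},
\]
so that $f$ and the $l_i$ vanish at $z=0$. Choose $n\ge1$ such that at every $p$ the $n$-jets of the $l_i$ are distinct. For $0\le j<n$ let $l_i^j$ be the Taylor polynomial of $l_i$ of degree $j$, and let $l_i^n=l_i$. Put
\[
N_j=f-\sum_il_i^j\pi_i .
\]
Thus $N_0=f$, and $N_n$ is the nilpotent part of $f$. The eigenspaces of $\sum_il_i^j\pi_i$ in $V$ are called the \emph{$j$-clusters}. Each $j$-cluster lies in a $(j-1)$-cluster, and the only $0$-cluster is $V$. Let $x_0$ be the weight given by the order of vanishing of sections of $E$.

A \emph{filtration} $\xi$ of $E$ is a decreasing, left continuous family of subbundles $E^{\ge c}$, $c\in\R$, running from $E$ to $0$. Let $G_c=E^{\ge c}/E^{>c}$ be its graded pieces and $\xi_1\ge\dots\ge\xi_r$ its jumps, and put $|\xi|^2=\sum\xi_a^2$.

\begin{definition}
An \emph{admissible datum} consists of a filtration $\xi$ and, at each $p\in\p$, weights $x_1,\dots,x_n$ on $V$, such that
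\begin{enumerate}
\item[i)] over $X^\times$, $E^{\ge c}=\bigoplus_i(E^{\ge c}\cap E_i)$ and $\Phi^\nil E^{\ge c}\subset E^{\ge c+1}\otimes K_X$;
\item[ii)] $x_j$ splits along the $j$-clusters, and $x_j(N_j)\ge j$.
\end{enumerate}
Writing $\deg(\,\cdot\,;x_n)$ for the degree formed with the weights induced by the $x_n$, we set
\begin{equation}\label{J}
J=\frac12\sum_{p\in\p}\Big(n|\xi|^2+\sum_{j=1}^nd(x_{j-1},x_j)^2\Big)-\sum_cc\,\deg(G_c;x_n).
\end{equation}
\end{definition}

The motivation is that in our approximate solution a section $v$ has length about $|z|^{x_j(v)}$ on the circle $t|z|^j=1$, and that $G_c$ is scaled by $t^{-c}$ away from $\p$.

\begin{proposition}\label{minimizer}
The functional $J$ attains its minimum on the set of admissible data, at a datum whose jumps and weights are rational.
\end{proposition}

\begin{proof}
Admissible data exist. One can filter $E$ by the saturated images of the powers of $\Phi^\nil$, and take $x_1=\dots=x_n$ with widely spaced values on bases of the $E_i$ in which $N_n$ is strictly triangular. Since $\deg E=0$, expanding \eqref{J} shows that $J$ is unchanged when $(\xi,x_j)$ is replaced by $(\xi+c,x_j+jc)$. We may therefore assume that $\xi_r=0$.

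\smallskip
\emph{Step 1. Sublevel sets are bounded.} For any choice $x$ of weights at the points of $\p$,
\begin{equation}\label{abel}
\sum_cc\,\deg(G_c;x)=\sum_{b<r}(\xi_b-\xi_{b+1})\deg(E^{\ge\xi_b};x),
\end{equation}
and $E^{\ge\xi_b}$ has rank $b$ whenever its coefficient is nonzero. Change the weight at one point from $x$ to $y$, and let $d_1\ge\dots\ge d_r$ be the numbers $y_a-x_a$ in a common adapted basis. On $\Lambda^bV$ we have $y\le x+d_1+\dots+d_b$. So the degree of a subbundle of rank $b$ increases by at most $d_1+\dots+d_b$, and \eqref{abel} increases by at most $\sum\xi_bd_b\le|\xi|\,d(x,y)$.

The subbundles $E^{\ge c}$ are $\Phi$-invariant. By stability, the nonzero proper ones have ordinary degree at most $-1$, so for $x=x_0$ the sum \eqref{abel} is at most $-\xi_1$. Passing from $x_0$ to $x_n$ in $n$ steps gives
\[
J\ge\xi_1+\frac12\sum_{p}\sum_{j=1}^n\big(d(x_{j-1},x_j)-|\xi|\big)^2 .
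\]
Along a minimizing sequence, then, $\xi_1\le C_0$ for some integer $C_0$, the distances $d(x_{j-1},x_j)$ are bounded, and the degrees $\deg(E^{\ge\xi_b};x_n)$ are bounded above.

\smallskip
\emph{Step 2. Reduction to one polytope.} The \emph{labels} of a datum are the jumps of $\xi$ and, for each $p$ and $j\ge1$, the values of $x_j$ on a normalized adapted basis, listed in order. A \emph{relabelling} replaces the jumps by numbers in $[0,C_0]$ with $\xi_r=0$, and the values by numbers in $[0,1]$, preserving all equalities and weak inequalities within each list. This composes $\xi$ and the $x_j$ with monotone functions. So the result does not depend on the bases, and adapted bases remain adapted.

By \eqref{entries} and its analogue for $\xi$, a relabelling is admissible exactly when certain differences of labels are at least certain integers. The admissible relabellings therefore form a compact rational polytope. As the labels are bounded, only finitely many polytopes occur.

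On this polytope, $d(x_{j-1},x_j)^2$ has the form $\sum_a(x_{j,a}-x_{j-1,w(a)}+m_a)^2$, with a permutation $w$ and integers $m_a$. Each $\deg(E^{\ge\xi_b};x_n)$ is the sum of a subset of the labels and an integer $m_b'$. By Step 1, along a minimizing sequence the $m_a$ are bounded and the $m'_b$ are bounded above. Pass to a subsequence on which the polytope, the pattern of equalities, the permutations, the subsets and the $m_a$ are constant, and every $m_b'$ is nonincreasing.

By \eqref{abel}, $J$ is nonincreasing in each $m_b'$. So if the first datum of the subsequence is given the labels of a later one, the resulting value of $J$ is at most that of the later datum. Hence the infimum of $J$ equals its minimum over the relabellings of the first datum.

There $J$ is a quadratic polynomial with rational coefficients. A minimum point lies in the relative interior of a face. The critical points of $J$ on the affine span of that face form a rational affine subspace, on which $J$ is constant. This subspace contains rational points of the face.
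\end{proof}

\subsection{Semistability of the graded objects}
Fix a minimizer of $J$. At each $p$ define one more weight by $x_{n+1}(e_a)=x_n(e_a)+\xi_a$, in a basis adapted to both $x_n$ and $\xi$. It does not depend on the basis, because $\{x_{n+1}\ge c\}=\sum_b\{x_n\ge c-b\}\cap E^{\ge b}$. For $j\le n$, the difference $N_{j-1}-N_j$ acts on each $j$-cluster by a scalar of order at least $j$. Together with admissibility this shows that, for $0\le j\le n$, both $x_j$ and $x_{j+1}$ split along the $j$-clusters, and
\begin{equation}\label{chain}
x_j(N_j)\ge j,\qquad x_{j+1}(N_j)\ge j+1 .
\end{equation}
We attach two kinds of filtered Higgs bundles to the minimizer.

\smallskip
\noindent\textbf{Exterior models.} Let $G^i=\bigoplus_cG^i_c$ be the graded bundle of $E_i$ with respect to $\xi$. Give $G_c^i$ the weights induced by $x_n-nc$. The field $\Phi^\nil$ induces a Higgs field $\psi$ which maps $G^i_c$ to $G^i_{c+1}\otimes K_X$. Since $x_n(N_n)\ge n$, the pair $(G^i,\psi)$ is a good filtered Higgs bundle on $(X,\p)$, with $\mathfrak a=0$.

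\smallskip
\noindent\textbf{Transition models.} Fix $p$ and $1\le j\le n$. The space $W=W(x_j)$ is the direct sum of the images of the $(j-1)$-clusters in the spaces $W_c(x_j)$. We call these summands \emph{blocks}. Each block carries the filtrations $\xi^\pm=\xi_{x_jx_{j\pm1}}$, and the endomorphisms $B$ and $B'$ induced by $z^{-j}N_{j-1}$ and $z^{-j}N_j$.

The eigenvalues of $z^{-j}N_j$ vanish at $0$, so $B'$ is nilpotent. On the images of the $j$-clusters within a block, $B-B'$ acts by distinct scalars. These images are thus the generalized eigenspaces of $B$, and $\xi^+$ splits along them. By \eqref{chain},
\begin{equation}\label{griffiths}
\xi^-(B\bar v)\ge\xi^-(\bar v)-1,\qquad \xi^+(B'\bar v)\ge\xi^+(\bar v)+1 .
\end{equation}
To each block we attach the trivial bundle with that fibre on $(\PP^1,\{0,\infty\})$, with Higgs field $j^{-1}B\,d\zeta$. Its weight at $0$ takes the values of $\xi^-$ on a constant basis splitting $\xi^-$. Its weight at $\infty$ is defined in the same way by $\xi^+$. By \eqref{griffiths} this filtered Higgs bundle is good. The polar parts $\mathfrak a$ at $\infty$ are $b\zeta/j$, where $b$ runs over the eigenvalues of $B$.

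\begin{proposition}\label{semistable}
All exterior and transition models are semistable of degree $0$.
\end{proposition}

\begin{proof}
\emph{Step 1. Transition models.} Let $U$ be a $B$-invariant subspace of a block. It is the sum of its intersections with the generalized eigenspaces of $B$. So $x_j$ has a normalized adapted basis, compatible with the $j$-clusters, such that $U$ is spanned by the $\bar e_a$ with $a$ in some set $I$. Define $x^s$ by adding $s$ to $x_j(e_a)$ for $a\in I$.

Consider the inequalities \eqref{entries} which express $x_j(N_j)\ge j$. The strict ones persist for small $s$. Equality holds exactly when $B'_{ab}\ne0$, and in that case $b\in I$ implies $a\in I$. So $x^s$ is an admissible replacement for $x_j$ when $0\le s\le s_0$, for some small $s_0>0$.

The weights $x^s$ with $0<s\le s_0$ all have the same lattices, and these include the lattices of $x_j$. Hence any basis adapted to $x^{s_0}$ is adapted to every $x^s$. Once it is normalized for $x_j$, $x^s$ is again obtained by raising the values on basis vectors whose classes span $U$. Choosing this basis adapted to $x_{j\pm1}$ as well, we find
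\[
\frac{d}{ds}\Big|_{s=0}\ \frac12\,d(x^s,x_{j\pm1})^2=-\deg_{\xi^\pm}U .
\]
If $j=n$, choose it compatible with $\xi$ instead. Then the derivative of $-\sum c\deg(G_c;x^s)$ is $-\deg_{\xi^+}U$, by the definition of $x_{n+1}$. In all cases minimality gives
\[
\deg_{\xi^-}U+\deg_{\xi^+}U\le0 .
\]
The left side is the degree of the constant subbundle with fibre $U$.

In particular every block has degree at most $0$. The variation $x_j+s$ is admissible for both signs of $s$, so the degrees of the blocks add up to $0$. Hence they all vanish. Finally, the dilations of $\zeta$ preserve the weights and rescale the Higgs field. A maximal destabilizing subbundle would be invariant under them, hence constant, and we have excluded this.

\smallskip
\emph{Step 2. Exterior models.} Let $U=\bigoplus U_c\subset G^i$ be a graded $\psi$-invariant subbundle. Refine $\xi$ by moving the jump of $U_c$ to $c+s$ and leaving that of $G_c/U_c$ at $c$. Since $\psi U_c\subset U_{c+1}\otimes K_X$, this is admissible for small $s\ge0$. The derivative of $J$ at $s=0$ is
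\[
n|\p|\sum_cc\,\rk U_c-\deg(U;x_n)=-\deg U,
\]
so $\deg U\le0$. The variation $\xi+s$ shows, as before, that every $G^i$ has degree $0$. The automorphism which acts by $e^{sc}$ on $G^i_c$ preserves the weights and rescales $\psi$. So a maximal destabilizing subbundle would be graded, and there is none.
\end{proof}

\begin{definition}\label{deflim}
Apply Lemma~\ref{model} to each $(G^i,\psi)$, and let $(G,k_\infty,A_\infty,\Psi_\infty)$ be the orthogonal sum of the resulting harmonic bundles on $X^\times$. Let $\Phi_\infty$ act by $\lambda_i$ on $G^i$. We call $(A_\infty,\Phi_\infty,\Psi_\infty)$ the \emph{limiting configuration} of $(E,\Phi)$.
\end{definition}

We shall prove that this is the limit of $\mathbf c_t$. It follows that its gauge class does not depend on the minimizer. If the spectral curve is reduced, then $G^i=E_i$ is a line bundle with a single jump $c_i$, and $k_\infty|_{E_i}$ is a flat metric with
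\begin{equation}\label{weights}
|v|\asymp|z|^{x_n(v)-nc_i}
\end{equation}
for every nonzero meromorphic section $v$ of $E_i$ near $p$.

\section{The comparison estimate}

Fix a conformal metric on $X$. Let $U_0,\dots,U_m$ be an open cover, with functions $\chi_i\in\mathcal C_c^\infty(U_i;[0,1])$ such that $\max_i\chi_i=1$ everywhere. Put $D=\sum_i\int|\Delta\chi_i|$. Let $\Omega\subset U_0$ be an open set which meets no other $U_i$. Constants in this section depend only on $X$ and $r$.

\begin{lemma}\label{patch}
Let $\sigma_i$ be continuous functions on $U_i$ with $\Delta\sigma_i\ge-\rho_i$ weakly, where $\rho_i\ge0$ is integrable. Suppose that $|\sigma_i-\sigma_{i'}|\le R$ on all overlaps, with $R>0$. Then
\[
\int_\Omega|d\sigma_0|+\int_\Omega|\Delta\sigma_0|\le C\Big(RD+\sum_i\int_{U_i}\rho_i\Big).
\]
\end{lemma}

\begin{proof}
Let $\sigma=\max_i(\sigma_i+2R\chi_i)$, the maximum being taken over the indices for which $\sigma_i$ is defined. Where $\chi_i=0$, and in particular near $\partial U_i$, the index $i$ does not realize the maximum. So $\sigma$ is locally the maximum of a fixed finite family of functions. It is therefore continuous, and
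\[
\Delta\sigma\ge-\rho,\qquad\rho=\sum_i(\rho_i+2R|\Delta\chi_i|),
\]
on all of $X$. The measure $\Delta\sigma$ has total mass $0$, so its total variation is at most $2\int\rho$. The gradient of the Green function of $X$ is integrable, uniformly in the pole, so also $\int_X|d\sigma|\le C\int\rho$. On $\Omega$ we have $\sigma=\sigma_0+2R$.
\end{proof}

The next estimate is uniform in $g$, however large the ratios of its singular values are.

\begin{lemma}\label{polar}
Let $g$ be a smooth path in $\mathrm{GL}(r,\C)$, and put $u=g(g^*g)^{-1/2}$ and $\gamma_q=\Lambda^qg$. Then $|\dot u|\le C\sum_{q=1}^r|\dot\gamma_q|/|\gamma_q|$.
\end{lemma}

\begin{proof}
After multiplying on both sides by constant unitary matrices, we may assume that $g$ is diagonal at the given time, with entries $g_1\ge\dots\ge g_r>0$. Differentiating the polar decomposition gives
\[
\dot u_{ab}=\frac{\dot g_{ab}-\overline{\dot g_{ba}}}{g_a+g_b}.
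\]
We have $|\gamma_q|\asymp g_1\cdots g_q$. For $a<b$, the numbers $g_1\cdots g_{a-1}\dot g_{ab}$ and $g_1\cdots g_{a-1}\dot g_{ba}$ are entries of $\dot\gamma_a$. This bounds the off-diagonal entries of $\dot u$. The first diagonal entry of $\dot\gamma_q$ is $g_1\cdots g_q\sum_{a\le q}\dot g_{aa}/g_a$. Taking differences of these sums bounds the diagonal entries.
\end{proof}

\begin{proposition}\label{comparison}
Let $h$ be a harmonic metric on a Higgs bundle $(E,\theta)$ over $X$. Let $k_i$ be metrics on $E|_{U_i}$ with $k_i\le e^Rk_{i'}$ on all overlaps, and suppose that
\[
\eps:=RD+\sum_i\int_{U_i}|\Hi(k_i)|\le1 .
\]
Then the unitary part $u$ of the identity map $(E,k_0)\to(E,h)$ satisfies
\[
\int_\Omega\big(|\nabla u|+|\theta u-u\theta|\big)\le C\sqrt\eps ,
\]
where $\nabla$ is induced by the two Chern connections.
\end{proposition}

\begin{proof}
For a metric $k$, let $\gamma_q$ be the identity map $(\Lambda^qE,k)\to(\Lambda^qE,h)$, and put
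\begin{equation}\label{sigma}
\sigma^q(k)=\log|\gamma_q|^2 .
\end{equation}
The section $\gamma_q$ is holomorphic and is annihilated by the induced Higgs field $\theta$. In particular $\theta^*\gamma_q$ is orthogonal to $\gamma_q$. Since $\Hi(h)=0$, \eqref{bochner} gives
\begin{equation}\label{sub}
\Delta\sigma^q(k)\ge c\,\frac{|(\nabla\gamma_q)^\perp|^2+|\theta^*\gamma_q|^2}{|\gamma_q|^2}-C|\Hi(k)| .
\end{equation}
Also $|\sigma^q(k_i)-\sigma^q(k_{i'})|\le qR$. By Lemma~\ref{patch}, both $d\sigma^q(k_0)$ and $\Delta\sigma^q(k_0)$ are $O(\eps)$ in $L^1(\Omega)$. Hence so is the quotient in \eqref{sub} for $k=k_0$. The component of $\nabla\gamma_q$ along $\gamma_q$ is $\partial\sigma^q(k_0)\,\gamma_q$. By the Cauchy--Schwarz inequality,
\[
\int_\Omega\frac{|\nabla\gamma_q|+|\theta^*\gamma_q|}{|\gamma_q|}\le C\sqrt\eps .
\]
The connections $\nabla$ and $\nabla'=\nabla+\theta-\theta^*$ are unitary on both $(E,k_0)$ and $(E,h)$, each adjoint being taken for the respective metric. Apply Lemma~\ref{polar} in frames which are parallel along a curve. It shows that $\nabla u$ and $\nabla'u$ are $O(\sqrt\eps)$ in $L^1(\Omega)$. The $(1,0)$-part of $\nabla'u-\nabla u$ is $\theta u-u\theta$.
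\end{proof}

\section{Gluing construction}

\subsection{Approximate solutions}
From now on $\Hi$ is formed with the Higgs field $t\Phi$. Near each $p\in\p$ put
\[
\kappa=\frac{T}{|\log|z||},\qquad\text{so that}\qquad|z|^\kappa=t^{-1}.
\]
For a small $\eta\in(0,1/4)$ we cover $X$ by the following regions:
\begin{itemize}
\item the \emph{discs} $\{\kappa<1-\eta\}$;
\item the \emph{necks} $\{j+\eta<\kappa<j+1-\eta\}$, for $1\le j<n$;
\item the \emph{transition regions} $\{|\kappa-j|<2\eta\}$, for $1\le j\le n$;
\item the \emph{exterior region}, which is the complement of the sets $\{\kappa\le n+\eta\}$.
\end{itemize}
All regions but the last lie in the sets $\{|z|\le t^{-1/(n+1)}\}$. We call two families of metrics \emph{close} if each is at most $T^C$ times the other.

\begin{proposition}\label{approx}
If $\eta$ is small enough and $t$ is large, each region carries a metric $k$ on $E$ with $\int|\Hi(k)|\le C/T$, and these metrics are close on the overlaps. For the exterior metric $k^\ext$ there are isometries $(E,k^\ext)\to(G,k_\infty)$ which carry $E_i$ to $G^i$, and under which the Chern connection and $t\Phi^\nil$ converge to $A_\infty$ and $\Psi_\infty$ in $\mathcal C^\infty_{\mathrm{loc}}(X^\times)$.
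\end{proposition}

\begin{proof}
For $0\le j\le n$ choose a basis $e^j=(e_a)$ adapted to $x_j$ and $x_{j+1}$ and compatible with the $j$-clusters. For $j=n$ take it compatible with $\xi$ as well. Put $q_a=x_{j+1}(e_a)-x_j(e_a)$ and $x_a(\kappa)=x_j(e_a)+(\kappa-j)q_a$. Let $k^j$ be the flat metric in which the $e_a$ are orthogonal and
\begin{equation}\label{kj}
|e_a|=|z|^{x_a(\kappa)}=|z|^{x_j(e_a)}\,|tz^j|^{-q_a}.
\end{equation}
It does not change if the $e_a$ are multiplied by powers of $z$. In the corresponding unitary frame, a nonzero entry of $tN_j$ has size comparable to $|z|^{\omega_{ab}(\kappa)}$, where
\[
\omega_{ab}(\kappa)=\ord(N_j)_{ab}+x_a(\kappa)-x_b(\kappa)-\kappa .
\]
This function is affine with slope $q_a-q_b-1$. By \eqref{chain} it is nonnegative on $[j,j+1]$. For any metric which makes the $j$-clusters orthogonal, $[f,f^*]=[N_j,N_j^*]$.

\smallskip
\emph{Step 1. Discs.} We use $k^0$. We may take $e^0$ to be a holomorphic frame of $E$, so $k^0$ is smooth at $p$. Since $f$ vanishes at $0$, we have $\omega_{ab}(0)\ge1$. Hence $\omega_{ab}(\kappa)\ge1-\kappa$ on $[0,1]$, and $|tf|\le Ct|z|$. The integral of $|\Hi(k^0)|$ over the disc is therefore $O(t^{2-2/(1-\eta)})$.

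\smallskip
\emph{Step 2. Necks.} We use the flat metric obtained from $k^j$ by multiplying $|e_a|$ by $T^{-q_a}$. It is close to $k^j$, and the entries of $tN_j$ now have size $|z|^{\omega_{ab}(\kappa)}T^{q_b-q_a}$. If $\omega_{ab}$ vanishes identically, then $q_a-q_b=1$ and the entry is $O(1/T)$. Otherwise $\omega_{ab}$ has a positive lower bound on the neck, and the entry is $O(t^{-c})$. The neck has area $O(T)$ for $|dz/z|^2$, so the integral of $|\Hi|$ is $O(1/T)$.

\smallskip
\emph{Step 3. Transition regions.} Put $\zeta=tz^j$. On the region, $|\log|\zeta||\le4\eta T\le T$. Apply Lemma~\ref{model} with $L=T$ to each transition model, pull the metric back by $\zeta$, and multiply it by $|z|^{2c}$ if the block lies in $W_c(x_j)$. The orthogonal sum is a metric $k_W$ on the trivial bundle with fibre $W$. By conformal invariance, its error for the Higgs field $j^{-1}B\,d\zeta=\zeta B\,dz/z$ has integral $O(1/T)$.

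Normalize $e^j$ and $e^{j-1}$ for $x_j$. Sending basis vectors to their classes gives two isomorphisms $\iota_+,\iota_-\colon V\to W\otimes_\C\K$, one for each basis. We use the metric $k=\iota_+^*k_W$, for which the $(j-1)$-clusters are orthogonal. The endomorphisms
\[
P_1=z^{-j}N_{j-1}-\iota_+^{-1}B\iota_+,\qquad P_2=\iota_+^{-1}\iota_--1
\]
act by zero on $W$, so $x_j(P_1),x_j(P_2)\ge c_0>0$. By Lemma~\ref{model} b), $k$ is within a factor $t^{C\eta}$ of the reference metric of $x_j$, where $C$ does not depend on $\eta$. Therefore
\[
|P_1|_k+|P_2|_k\le t^{C\eta-c_0/(n+1)},\qquad|\zeta|+|B|_{k_W}\le t^{C\eta}.
\]
We have $tN_{j-1}=\zeta(\iota_+^{-1}B\iota_++P_1)$. If $\eta$ is small, the terms involving $P_1$ contribute $O(t^{-c})$ to $\int|\Hi(k)|$, and $k$ is within a factor $2$ of $\iota_-^*k_W$. We fix such an $\eta$.

On the outer overlap $|\zeta|$ is large, and Lemma~\ref{model} b) and \eqref{kj} show that $k$ is close to $k^j$. On the inner overlap $|\zeta|$ is small. The elements $e_a$ of $e^{j-1}$ have $k^{j-1}$-length $|z|^{x_j(e_a)}|\zeta|^{\xi^-(\bar e_a)}$. So there $\iota_-^*k_W$, and hence $k$, is close to $k^{j-1}$.

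\smallskip
\emph{Step 4. The exterior region.} The bases $e^n$ split the filtration $\xi$ of each $E_i$ near $\p$. Extend these splittings smoothly, so as to identify $E_i$ with $G^i$ over $X^\times$. Let $t^{-\xi}$ act by $t^{-c}$ on $G_c$. Let $k_T=g_T^*k_\infty$ be the sum of the metrics which Lemma~\ref{model} gives for the exterior models with $L=T$, and put $k^\ext=(t^{-\xi})^*k_T$. The exterior region lies in $\{|z|\ge e^{-T}\}$ near $\p$, so by Lemma~\ref{model} b) this metric is close to $k^n$ there.

Conjugation by $t^{-\xi}$ turns $(\delb_E,t\Phi^\nil)$ into $(\delb_G+\beta_t,\psi+\nu_t)$. The form $\beta_t$ has fixed compact support. By admissibility, $\beta_t$ and $\nu_t$ are $O(t^{-c})$ with all derivatives on compact sets. Near $p$, $\nu_t$ consists of the entries of $tN_n\,dz/z$ with $q_a-q_b>1$. With respect to the reference metric of $G$ and $|dz/z|$, they have size at most
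\[
C|z|^{\omega_{ab}(\kappa)}\le C\,|tz^n|^{-(q_a-q_b-1)}=O(t^{-c}),
\]
because $|tz^n|\ge t^{\eta/(n+\eta)}$ in the exterior region. In the same norm $\psi$ is bounded.

Passing to $k_T$ costs only powers of $T$, by Lemma~\ref{model} a) and b). The semisimple part of $\Phi$ does not contribute to $\Hi$, since the $E_i$ are orthogonal. So Lemma~\ref{model} c) gives $\int|\Hi(k^\ext)|\le C/T+O(t^{-c})$. By Lemma~\ref{model} a), the maps $g_Tt^{-\xi}$ are the required isometries.
\end{proof}

\subsection{Convergence in the split case}
Choose cut-off functions for this cover which are fixed functions of $\kappa$, constant for $\kappa\le1/2$ and for $\kappa\ge n+1$. They are fixed functions of $T^{-1}\log|z|$, so $D=O(1/T)$. By Proposition~\ref{approx} we can take $R=O(\log T)$. Thus Proposition~\ref{comparison} applies with $\eps=O(\eps_t)$. It gives isometries $u_t\colon(E,k^\ext)\to(E,h_t)$ such that
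\begin{equation}\label{main}
\int_K\big(|\nabla u_t|+t|\Phi u_t-u_t\Phi|\big)\le C\sqrt{\eps_t}
\end{equation}
for every compact $K\subset X^\times$ and all large $t$.

\begin{proposition}\label{split}
In the split case, every subsequential limit of $\mathbf c_t$ is gauge equivalent to the limiting configuration of Definition~\ref{deflim}.
\end{proposition}

\begin{proof}
On the target of $u_t$, use gauges in which $\mathbf c_t$ converges along the given sequence. On the source, use the isometries of Proposition~\ref{approx}. Let $\pi'_{i,t},\Psi'_t$ and $\pi_i,\Psi_t$ represent the eigenprojections and $t\Phi^\nil$ on the target and the source, respectively. All of them converge.

By \eqref{main} and Rellich's theorem, a subsequence of $u_t$ converges in $L^1_{\mathrm{loc}}$ and almost everywhere. The limit $u$ is unitary and is parallel for the limiting connections. Put $u_t^{il}=\pi'_{i,t}u_t\pi_l$. The second term of \eqref{main} gives
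\[
t(\lambda_i-\lambda_l)u_t^{il}+\Psi'_tu_t^{il}-u_t^{il}\Psi_t\longrightarrow0\quad\text{in }L^1_{\mathrm{loc}} .
\]
For $i\ne l$ this forces $u_t^{il}\to0$, so $u$ intertwines the semisimple fields. For $i=l$ it shows that $u$ intertwines the limits of $\Psi_t$ and $\Psi'_t$.
\end{proof}

\subsection{The general case}\label{general}
Now let $(E,\Phi)$ be any polystable Higgs bundle. Choose a connected finite cover $\varpi\colon Y\to X$, unramified over $X^\times$ and of degree divisible by $r$, on which the eigenvalues of $\Phi$ are single-valued. Tensor $\varpi^*E$ with an $r$-th root of $\varpi^*(\det E)^{-1}$, carrying the induced metric. This twist does not depend on $t$, and it turns $\varpi^*h_t$ into a harmonic metric on $Y$. The twisted bundle is therefore a sum of stable Higgs bundles of degree $0$, each of which is in the split case. By uniqueness, the harmonic bundle for each $t$ is isomorphic to the orthogonal sum of those of the summands.

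\begin{proof}[Proof of Theorem~\ref{thm1}]
By Proposition~\ref{split}, all subsequential limits $\mathbf c$ of $\mathbf c_t$ have the same pull-back $\mathbf c'$ to $\varpi^{-1}(X^\times)$, up to isomorphism. Each $\mathbf c$ is an orthogonal summand of $\varpi_*\varpi^*\mathbf c\cong\varpi_*\mathbf c'$. The parallel endomorphisms of $\varpi_*\mathbf c'$ which commute with both Higgs fields and their adjoints form a finite-dimensional $C^*$-algebra. Such an algebra has only finitely many orthogonal projections up to unitary conjugation. So there are only finitely many gauge classes of limits.

Let $K_\nu$ be a compact exhaustion of $X^\times$. By the Arzel\`a--Ascoli theorem,
\[
\sum_\nu2^{-\nu}\min\Big(1,\inf_g\sup_{K_\nu}|g^*\mathbf c_1-\mathbf c_2|\Big)
\]
is a metric on gauge classes of smooth triples. The class of $\mathbf c_t$ depends continuously on $t$, by the implicit function theorem applied to the stable summands of $(E,\Phi)$. By Proposition~\ref{compact} this path is relatively compact for $t\ge1$, and its limit points are the classes of the smooth subsequential limits. The limit set of such a path is connected. Being finite, it is a single class $[\mathbf c_\infty]$.

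Proposition~\ref{compact} now implies that $\inf_g\|g^*\mathbf c_t-\mathbf c_\infty\|_{\mathcal C^\nu(K_\nu)}\to0$ for every $\nu$. A diagonal choice gives the gauge transformations $g_t$.
\end{proof}

\section{The rate of convergence}

In this section the spectral curve is reduced. Let $\hat h_t$ be the metric over $X^\times$ which agrees with $h_t$ on the eigenlines and makes them orthogonal. It is obtained from $h_t$ by the endomorphism $\sum\pi_i^*\pi_i$. By Proposition~\ref{compact}, this differs from the identity by an exponentially small term on compact sets, with all covariant derivatives. The difference of the two Chern connections, and their trace-free curvatures, are therefore exponentially small in the same sense.

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Consider first the split case. Then $k^\ext$ is an orthogonal sum of constant multiples of the flat metrics \eqref{weights}. For $I\subset\{1,\dots,r\}$, let $v_I=\log(h_t/k^\ext)$ on the line $\bigwedge_{i\in I}E_i$, and write $v_i=v_{\{i\}}$. These functions are subharmonic by \eqref{bochner}, and the function \eqref{sigma} is
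\[
\sigma^q(k^\ext)=\log\sum_{|I|=q}e^{v_I}.
\]
On compact sets, $\Delta v_i$ and $\sum_{i\in I}v_i-v_I$ are exponentially small with all derivatives.

Choose an open set $\Omega$ with $K\subset\Omega\Subset X^\times$, and $\chi\in\mathcal C_c^\infty(X^\times)$ equal to $1$ on $\Omega$. Put
\[
\tilde\sigma^q=\max_{|I|=q}\Big(v_I+\chi\Big(\sum_{i\in I}v_i-v_I\Big)\Big).
\]
Then $\Delta\tilde\sigma^q\ge-Ce^{-ct}$ and $|\tilde\sigma^q-\sigma^q(k^\ext)|\le C$. Apply Lemma~\ref{patch} to $\tilde\sigma^q$ on the exterior region and to $\sigma^q(k)$ on the other regions. This gives $\int_\Omega|d\tilde\sigma^q|\le C\eps_t$.

On $\Omega$, the difference $\tilde\sigma^q-\tilde\sigma^{q-1}$, with $\tilde\sigma^0=0$, is the $q$-th largest of the $v_i$. At almost every point the differentials of these differences are a permutation of the $dv_i$. Hence $\int_\Omega|dv_i|\le C\eps_t$, and interior elliptic estimates give
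\begin{equation}\label{dv}
\|dv_i\|_{\mathcal C^s(K)}\le C_{K,s}\,\eps_t .
\end{equation}

In general, pass to the cover $Y$ of Section~\ref{general}. The stable summands there have disjoint spectra, so they are orthogonal for every $t$, and \eqref{dv} holds on each of them. The metric $\hat h_t$ is a metric on the eigenline bundle over the part of the spectral curve above $X^\times$. Choose $a_t$ so that $a_t^*\hat h_t$ is independent of $t$ at one point of each component. Integrating \eqref{dv} shows that $a_t^*\hat h_t$ converges at the rate $\eps_t$ after pull-back to $Y$, and hence on $X^\times$. The same follows for $a_t^*h_t$. The weights of the limit on $Y$ are given by \eqref{weights}. They are rational by Proposition~\ref{minimizer}, and so are the weights on $X$.
\end{proof}

\subsection{An example}
Let $X$ be hyperelliptic of genus $4$, and let $p_1\ne p_2$ be exchanged by the involution. There is a holomorphic $1$-form $\omega$ with divisor $3p_1+3p_2$. After scaling $\omega$, we may assume that $\omega=d(z^4)$ on disjoint coordinate discs $\{|z|<2\}$ around these points. Put $\ell=1$ at $p_1$ and $\ell=3$ at $p_2$.

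Choose line bundles with $\deg L_+=-3$, $\deg L_-=-1$ and $L_+\otimes L_-=\mathcal O(-p_1-3p_2)$. In each disc choose frames $e_\pm$ with $e_+\otimes e_-=z^\ell$. Let $E\supset L_+\oplus L_-$ be the bundle generated in the discs by $e_-$ and $z^{-\ell}(e_+-e_-)$, and equal to $L_+\oplus L_-$ elsewhere. Let $\Phi$ act by $\pm\omega$ on $L_\pm$.

Then $\det E$ is trivial, and $\Phi$ is holomorphic because $\ell\le3$. The only invariant line subbundles are $L_\pm$, so $(E,\Phi)$ is stable. We normalize $h_t$ by $|e_+\wedge e_-|=|z|^\ell$. The numerical data are chosen so that $p_1$ sits exactly at a corner of the piecewise linear rule of \cite{Mo16}.

\begin{proof}[Proof of Theorem~\ref{thm3}]
Put $u_\pm=\log|e_\pm|_{h_t}$. By \eqref{bochner}, the measures $\mu_\pm=\Delta u_\pm/2\pi$ are nonnegative. Up to a constant factor they are the curvature forms of $L_\pm$, so they are defined on all of $X$, with total masses $3$ and $1$. Outside the two unit discs they are exponentially small.

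Let $a_\pm$ be their masses in one of the unit discs. The function $v=u_++u_--\ell\log|z|$ is $-\log\sin\vartheta$, where $\vartheta$ is the angle between the eigenlines. It is exponentially small near $|z|=1$, with its derivatives. So $a_++a_--\ell$ is exponentially small. Writing $\alpha=\alpha(t)$ for the value of $a_-$ at $p_1$, we have, up to exponentially small errors,
\begin{equation}\label{masses}
(a_+,a_-)=(1-\alpha,\alpha)\ \text{ at }p_1,\qquad(a_+,a_-)=(2+\alpha,1-\alpha)\ \text{ at }p_2 .
\end{equation}
By \eqref{dv} there is $M=M(t)$ such that $u_\pm=\pm M+O(1)$ on both unit circles. In each disc, then,
\begin{equation}\label{green}
u_\pm(z)=\pm M+O(1)+\int_{|y|<1}\log\Big|\frac{z-y}{1-\bar yz}\Big|\,d\mu_\pm(y).
\end{equation}
Set $\rho=t^{-1/4}$, $M_\pm=\pm M+a_\pm\log\rho$ and $b=M_+-M_-$.

\smallskip
\emph{Step 1. An estimate for $b$.} Write $t\Phi=\varphi\,dz$. The eigenvalues of $\varphi$ are $\pm l$, where $l=4tz^3$. By \eqref{simpson}, $|\varphi|\le C/\rho$ on $\{|z|\le\rho\}$. So the curvature is $O(\rho^{-2})$ there. Since $|\varphi|\asymp|l|/\sin\vartheta$, we also get $v\le C$ on $|z|=\rho$. Jensen's formula for $v$ on $\{\rho<|z|<1\}$ now gives
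\[
\int_{\rho<|y|<1}\log(|y|/\rho)\,d(\mu_++\mu_-)\le C .
\]
With \eqref{green}, this shows that $u_\pm\le M_\pm+C$ on $\{|z|\le\rho\}$.

Suppose that $b\ge0$. By the curvature bound, $\log|z^{-\ell}(e_+-e_-)|+C|z|^2/\rho^2$ is subharmonic on $\{|z|\le\rho\}$. Hence $|e_+-e_-|\le Ce^{M_+}(|z|/\rho)^\ell$ there. On the circle of radius $\rho e^{-b/\ell}$ it follows that $u_+\le M_-+C$. By \eqref{green}, the mean of $u_+$ on that circle is at least $M_+-a_+b/\ell-C$. Comparing the two bounds, and arguing symmetrically for $b\le0$, we obtain
\begin{equation}\label{bbound}
(\ell-a_+)\,b\le C\ \text{ if }b\ge0,\qquad(\ell-a_-)\,|b|\le C\ \text{ if }b\le0 .
\end{equation}

Let $b_1,b_2$ be the values of $b$ at $p_1,p_2$. By \eqref{masses},
\[
b_2=2M-(1+2\alpha)T/4+o(1),\qquad b_1=b_2+\alpha T+o(1).
\]
The second inequality in \eqref{bbound} gives $b_2\ge-C$, so $b_1\ge\alpha T-C$. The first inequality at $p_1$ then forces $\alpha\to0$. Finally, the first inequality at $p_2$ gives $b_2\le C$, that is,
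\begin{equation}\label{Mbound}
4M\le(\tfrac12+\alpha)T+C .
\end{equation}

\smallskip
\emph{Step 2. A lower bound for $\alpha$.} Near $p_1$ put $w=\langle e_+,e_-\rangle/|e_-|^2$. Since $e_+(0)=e_-(0)$ in $E$, we have $w(0)=1$. The vector $e^\perp=e_+-we_-$ is orthogonal to $e_-$ and has length $|z|e^{-u_-}$. Direct computation gives
\[
|e_-|^2\,\partial_{\bar z}w=\langle e^\perp,\nabla_ze_-\rangle,\qquad
2lw\,|e_-|^2=\langle e^\perp,\varphi^*e_-\rangle .
\]
By \eqref{bochner}, therefore,
\[
|\partial_{\bar z}w|^2+4|lw|^2=\tfrac12|z|^2e^{-4u_-}\Delta u_- .
\]
Cut $w$ off on the annulus $\{\rho/2<|z|<\rho\}$, where $|l|\asymp1/\rho$, and apply the Cauchy--Pompeiu formula at $0$. This gives
\[
1\le C\int_{|z|<\rho}\frac{|\partial_{\bar z}w|+|lw|}{|z|}
\le C\alpha^{1/2}\Big(\int_{|z|<\rho}e^{-4u_-}\Big)^{1/2}.
\]
In particular $\alpha>0$. By \eqref{green} and Jensen's inequality for the probability measure $\mu_-/\alpha$,
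\[
e^{-4u_-(z)}\le Ce^{4M}\,\alpha^{-1}\!\int_{|y|<1}|z-y|^{-4\alpha}\,d\mu_-(y).
\]
As $\alpha\to0$, the integral of the right side over $\{|z|<\rho\}$ is at most $Ce^{4M}\rho^{2-4\alpha}$. By \eqref{Mbound} this is at most $Ce^{2\alpha T}$. Hence $\alpha e^{2\alpha T}\ge c$, and so $\alpha\ge\eps_t/3$ for large $t$.

\smallskip
\emph{Step 3. Holonomy.} Let $K$ be the unit circle around $p_1$. Up to exponentially small errors, the holonomy of $A_t$ along $K$ is that of the Chern connection of $\hat h_t$, and by \eqref{masses} its eigenvalues are $e^{\pm2\pi i\alpha}$. Since $\alpha\to0$, the holonomy of $A_\infty$ is the identity. The holonomies of two unitary connections differ by at most a constant times their $\mathcal C^0$-distance on $K$. Thus $\|g^*A_t-A_\infty\|_{\mathcal C^0(K)}\ge c\,\eps_t$ for every unitary gauge transformation $g$.
\end{proof}

\end{document}
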